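\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Fact}[Theorem]{Fact}
\newenvironment{Proof}[1][Proof]{\noindent{\bf #1}\quad}{\quad$\blacksquare$\bigskip}
\renewcommand{\labelenumi}{{\rm(\arabic{enumi})}}
\def\Q{\mathbb{Q}}
\def\C{\mathfrak{C}}
\def\N{\mathcal{N}}
\def\tp{{\rm tp}}
\def\Aut{{\rm Aut}}
\def\Autf{{\rm Autf}}
\def\Ind{{\rm Ind}}
\def\eqL{\equiv^{\rm L}}
\def\ind{\mathrel{\downarrow}}
\def\indK{\ind^{K}}
\def\indN{\ind^{\N}}
\def\seq#1#2{\langle#1 : #2\rangle}

\title{Kim-Independence over Arbitrary Sets\\ without the Existence Axiom}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
If $T$ is NSOP$_1$, then Kim-independence over models extends to a relation over arbitrary sets which satisfies extension, symmetry, transitivity, Kim's lemma and the independence theorem for Lascar strong types. The existence axiom for nonforking is not assumed. Every NSOP$_1$ theory is $G$-compact over every set. If $T$ is any first-order theory, then total $\ind^{bu}$-Morley sequences exist over every set, in ZFC.
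\end{abstract}

\section{Introduction}

In \cite{KR1,KR2}, Kaplan and Ramsey developed Kim-independence for NSOP$_1$ theories. It is symmetric and transitive, and it satisfies Kim's lemma and the independence theorem. Its base has to be a model, whereas the corresponding results for simple theories hold over any set \cite{KP}. Dobrowolski, Kim and Ramsey \cite{DKR} obtained Kim's lemma, symmetry, the independence theorem for Lascar strong types and $G$-compactness over arbitrary sets under the {\em existence axiom}, which says that no type forks over its own domain. Chernikov, Kim and Ramsey \cite{CKR} added transitivity and witnessing under the same axiom.

It was asked in \cite{DKR} whether the axiom holds in every NSOP$_1$ theory, and Mutchnik \cite{Mu} gave a counterexample. B.~Kim, J.~Kim and Lee \cite{KKL} showed that no type Kim-forks over its own domain. As far as we know, it has remained open whether every NSOP$_1$ theory has a symmetric independence relation over sets with the independence theorem, and whether every such theory is $G$-compact.

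We answer both questions positively (Theorems \ref{th:main} and \ref{th:G}). Our relation agrees with Kim-independence over models, and with that of \cite{DKR} when the existence axiom holds.

The argument starts from a device of Kikyo \cite{Ki}. To show that certain theories with an automorphism have no model companion, he takes the Skolem hull of an indiscernible sequence with two halves. A parameter from the hull involves only finitely many indices, so the end of the first half is free to slide. The average type of that half is therefore complete over the hull, even in the presence of the independence property, and can be used in an amalgamation. We slide indices in the same way. This produces a sequence which is a coheir sequence over two models at once, and the independence theorem then carries information from either model to the other.

Skolem hulls themselves will not do. They all contain the hull of the empty set, which is a model, so they only give results over that model. We replace them by pieces of an iterated ultrapower built from a minimal idempotent ultrafilter. Iterated ultrapowers go back to Gaifman \cite{Ga}. The minimality condition comes from the fundamental order of Lascar and Poizat \cite{LP}, and is close to Newelski's almost periodic types \cite{Ne}.

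The construction works in any theory. Hanson \cite{Ha} used an Erd\H{o}s cardinal to produce total Morley sequences for bounded ultraimaginary independence. In the last section we remove the large cardinal, for first-order theories and ordinary parameter sets.

\section{Preliminaries}

$T$ is a complete theory with a monster model $\C$. Sets, tuples and models are small, and tuples may be infinite. We often regard a model as a tuple enumerating it.

The group $\Autf(\C/A)$ is generated by the automorphisms fixing pointwise some model containing $A$. Its orbits are the {\em Lascar strong types} over $A$, and $a\eqL_A b$ means that $a$ and $b$ have the same one. For each length there are boundedly many of them. The terms of an infinite $A$-indiscernible sequence have the same Lascar strong type over $A$. If $a$ contains a model, $a\eqL a'$ and $ab\equiv a'b'$, then $ab\eqL a'b'$. The relation ``$a\equiv_P b$ for some model $P\supseteq A$'' is type-definable over $A$. For these facts see \cite{CLPZ}.

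``By Ramsey'' refers to the extraction, from an infinite sequence, of an $X$-indiscernible sequence realizing its EM-type over $X$. If the given sequence is indiscernible over $X_0\subseteq X$, we may keep the sequence and move $X$ over $X_0$ instead.

\begin{Definition}{\rm
We write $B\le_X P$ if every formula over $X$ which is realized in $B$ is realized in $P$. A model $P$ is {\em minimal over $X$} if $P\le_X Q$ for every model $Q$ with $Q\le_X P$.
}\end{Definition}

The relation $\le_X$ is transitive, and it depends only on $\tp(B/X)$ and $\tp(P/X)$.

\begin{Lemma}\label{le:fs}
Let $P$ be a model.
\begin{enumerate}
\item If $B\le_X P$ and $X\subseteq Y$, then $B'\le_Y P$ for some $B'\equiv_X B$.
\item For all $B$ and $X$ there is $B'\equiv_P B$ with $B'\le_X P$.
\item If $B\le_X P$, then for every $C$ there is $C'\equiv_B C$ with $BC'\le_X P$.
\item If $B\le_X P$, then tuples from $X$ with the same type over $P$ have the same type over $B$.
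\item If $P$ is minimal over $X$, it is minimal over every subset of $X$.
\end{enumerate}
\end{Lemma}

\begin{Proof}
(1), (2) and (4) are the usual facts on finitely satisfiable types, and (5) follows from (1). If (3) fails, compactness gives $\theta(b,z)\in\tp(C/B)$ and a formula $\psi(y,z)$ over $X$, not realized in $P$, such that $\theta(b,z)$ implies $\psi(b,z)$. The formula $\exists z\,\theta\wedge\forall z(\theta\to\psi)$ is then realized in $P$. Since $P$ is a model, so is $\psi$, a contradiction.
\end{Proof}

A {\em coheir sequence} over a model $M$ is an $M$-indiscernible sequence $\seq{b_n}{n<\omega}$ with $b_n\le_{Mb_{<n}}M$ for all $n$. Kim-independence over $M$ is denoted by $\indK_M$. We use NSOP$_1$ only through the following fact. Items (1)--(3) are in \cite{KR1}, and (4) is in \cite{KR2}.

\begin{Fact}[Kaplan--Ramsey]\label{fa:KR}
Let $T$ be NSOP$_1$ and let $M$ be a model.
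\begin{enumerate}
\item Let $p(x,b)=\tp(a/Mb)$, and let $\seq{b_n}{n<\omega}$ be any coheir sequence over $M$ with $b_0=b$. Then $a\indK_M b$ if and only if $\bigcup_n p(x,b_n)$ is consistent.
\item $\indK_M$ satisfies monotonicity, symmetry and extension. If $a\le_{Mb}M$, then $a\indK_M b$.
\item If $a_1\equiv_M a_2$, $a_i\indK_M b_i$ and $b_1\indK_M b_2$, then there is $a\indK_M b_1b_2$ with $a\equiv_{Mb_i}a_i$ for $i=1,2$.
\item If $\seq{b_n}{n<\omega}$ is $M$-indiscernible, $b_n\indK_M b_{<n}$ for all $n$, and $\varphi(x,b_0)$ Kim-divides over $M$, then $\{\varphi(x,b_n):n<\omega\}$ is inconsistent.
\end{enumerate}
\end{Fact}

We note three consequences of (1). If a coheir sequence $B$ over $M$ is $Ma$-indiscernible, then $a\indK_M B$, because consecutive blocks of equal length again form a coheir sequence. If $a'\le_{Mb}a$ and $a\indK_M b$, then $a'\indK_M b$. When $\tp(b/M)$ is fixed, $a\indK_M b$ is a type-definable condition on $(a,b)$.

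\section{Towers of models}

In this section $T$ is arbitrary. For a sequence $\seq{N_t}{t\in\Q}$, the notations $N_{<t}$, $N_{(s,t)}$ and so on have the obvious meaning.

\begin{Definition}\label{de:tower}{\rm
A {\em tower} is an indiscernible sequence $\N=\seq{N_t}{t\in\Q}$ of models with the following properties.
\begin{enumerate}
\item If $s<t$ and $Y=N_{\le s}N_{\ge t}$, then $N_{(s,t)}\le_Y N_s$ and $N_{(s,t)}\le_Y N_t$.
\item Each $N_t$ is minimal over $N_{<t}$.
\end{enumerate}
A tower {\em over $A$} is a tower for the theory with constants for $A$.
}\end{Definition}

\begin{Theorem}\label{th:tower}
For every model $M$ there is a tower whose terms contain elementary copies of $M$.
\end{Theorem}

\begin{Proof}
Let $\Omega$ be the monoid of all maps $M\to M$. For ultrafilters $v,w$ on $\Omega$ define $v*w$ by
\[
Y\in v*w\iff(\forall^w h)(\forall^v g)\;g\circ h\in Y,
\]
where $\forall^v$ means ``for $v$-almost all''. This operation is associative, and continuous in $w$. Let $E$ be the set of all $v$ such that $M\models\varphi(m)$ implies $(\forall^v g)\,M\models\varphi(gm)$, for all formulas $\varphi$ and finite tuples $m$. It is a nonempty closed subsemigroup.

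Choose a minimal nonempty closed set $Z\subseteq E$ with $Z*E\subseteq Z$. Then $z*E=Z$ for every $z\in Z$. By the Ellis--Numakura lemma \cite{HS}, $Z$ contains an idempotent $u$. Thus
\begin{equation}\label{eq:u}
u*u=u,\quad\mbox{and for each $v\in E$ there is $w\in E$ with }u*v*w=u.
\end{equation}

Order $I=\Q\times\Q$ lexicographically. For $S=\{i_1<\dots<i_n\}\subseteq I$, identify $\Omega^S$ with $\Omega^n$, and define an ultrafilter $u^S$ on it by
\[
Y\in u^S\iff(\forall^u k_n)\cdots(\forall^u k_1)\;(k_1,\dots,k_n)\in Y.
\]
Suppose that $S\subseteq S'$ and that $i_j$ is the $l_j$-th element of $S'$. Put $l_0=0$ and define $\pi:\Omega^{S'}\to\Omega^S$ by
\[
\pi(k)_j=k_{l_{j-1}+1}\circ\cdots\circ k_{l_j}.
\]
As $u$ is idempotent, $\pi$ sends $u^{S'}$ to $u^S$. These maps are compatible, so the ultrapowers $M^{\Omega^S}/u^S$ form a directed system of elementary embeddings. We embed its limit in $\C$. For $F:\Omega^n\to M$, let $F[S]$ be the element represented by $F$, and call $S$ its support. The type of a tuple of such elements does not change when all the supports are moved by one order-preserving map.

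Let $N_t$ consist of the elements $F[S]$ such that $\emptyset\ne S\subseteq\{t\}\times\Q$ and $F$ has the form
\[
F(k_1,\dots,k_n)=k_1\bigl(F'(k_2,\dots,k_n)\bigr).
\]
This form is preserved when $S$ is enlarged. Since $u\in E$ and $k_1$ is the innermost variable, a formula holds of such elements with a common support exactly when it holds of the corresponding values $F'$ almost everywhere. Choosing witnesses for those values, we see by the Tarski--Vaught test that $N_t$ is a model. For $i\in\{t\}\times\Q$, sending $m$ to the element with support $\{i\}$ represented by $k_1\mapsto k_1(m)$ gives an elementary embedding $e_i:M\to N_t$.

Enumerate each $N_t$ by the functions $F'$ and the second coordinates of the supports. Then the sequence is indiscernible. Consider a formula with parameters in $N_{\le s}N_{\ge t}$ which is satisfied by elements of $N_{(s,t)}$. The parameters use finitely many indices. So we can slide the supports of these elements into $\{s\}\times\Q$, beyond the indices used there, or into $\{t\}\times\Q$, before the indices used there. This proves Definition \ref{de:tower}(1).

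It remains to prove minimality. Put $X=N_{<t}$. The type $p=\tp(\seq{e_i(m)}{m\in M}/X)$ is the same for all $i\in\{t\}\times\Q$. Fix one of these embeddings and call it $e$.

We claim first that $N_t\le_X e(M)$. Take a formula over $X$ satisfied by elements of $N_t$ with support $i_1<\dots<i_n$. The variables belonging to $i_2,\dots,i_n$ are the outermost ones, and the parameters do not depend on them. Fixing suitable values for them gives a solution in $e_{i_1}(M)$. This proves the claim.

If $q=\tp(\seq{c_m}{m\in M}/X)$ and $h\in\Omega$, put $q\cdot h=\tp(\seq{c_{hm}}{m\in M}/X)$, and let $q*v$ be the limit of $q\cdot h$ along $v$. Then $(q*v)*w=q*(v*w)$. Every formula realized in a realization of $q*v$ is realized in a realization of $q$. For $i<i'$ in $\{t\}\times\Q$, the definition of $u^S$ shows that the type of $e_{i'}(M)$ over $X$ is obtained from that of $e_i(M)$ by applying $u$. Hence $p*u=p$.

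Now let $Q\le_X N_t$ be a model. By Lemma \ref{le:fs}(2) there is a copy $M'$ of $M$ with $M'\le_X Q$. Then $M'\le_X e(M)$, so $\tp(M'/X)=p*v$ for some ultrafilter $v$ on $\Omega$. We have $v\in E$, because $M'$ and $M$ have the same type. With $w$ as in (\ref{eq:u}),
\[
\tp(M'/X)*w=p*u*v*w=p*u=p.
\]
Therefore $N_t\le_X e(M)\le_X M'\le_X Q$.
\end{Proof}

A tower is {\em $\lambda$-full} if $N_1$ contains a representative of every Lascar strong type of length at most $\lambda$. Automorphisms permute these types, so Theorem \ref{th:tower} gives a $\lambda$-full tower for every $\lambda$.

\section{NSOP$_1$ theories over an arbitrary set}

From here to the end of the section, $T$ is NSOP$_1$.

\begin{Theorem}\label{th:main}
There is an automorphism-invariant relation $a\ind_A b$, defined for all sets $A$, with the following properties.
\begin{enumerate}
\item It is preserved by passing to subtuples and by adding elements of $A$ on either side. If it fails, then some $\varphi(x,b)\in\tp(a/Ab)$ has no realization $a'$ with $a'\ind_A b$.
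\item $a\ind_A A$. If $a\ind_A b$, then for every $c$ there is $a'$ with $a'b\eqL_A ab$ and $a'\ind_A bc$.
\item If $a\ind_A b$, then $b\ind_A a$.
\item If $a_1\eqL_A a_2$, $a_i\ind_A b_i$ and $b_1\ind_A b_2$, then there is $a\ind_A b_1b_2$ with $ab_i\eqL_A a_ib_i$ for $i=1,2$.
\item Every $b$ begins an $A$-indiscernible sequence $\seq{b_n}{n<\omega}$ with $b_n\ind_A b_{<n}$ for all $n$. For every such sequence and $p(x,b)=\tp(a/Ab)$, we have $a\ind_A b$ if and only if $\bigcup_n p(x,b_n)$ is consistent.
\item If $A\subseteq B$, $a\ind_A B$ and $a\ind_B c$, then $a\ind_A Bc$.
\item If $\tp(a/Ab)$ does not divide over $A$, then $a\ind_A b$.
\end{enumerate}
It agrees with $\indK$ over models, and with Kim-independence in the sense of \cite{DKR} if $T$ satisfies the existence axiom.
\end{Theorem}

\begin{Theorem}\label{th:G}
If $a\eqL_A a'$, then $a\equiv_P a''\equiv_Q a'$ for some tuple $a''$ and models $P,Q\supseteq A$. Hence $\eqL_A$ is type-definable for tuples of every length, and $T$ is $G$-compact over $A$.
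\end{Theorem}

We add constants for $A$, which preserves NSOP$_1$, and omit $A$ from the notation. Fix $\lambda\ge|T|$ and a $\lambda$-full tower $\N$. Put $N=N_0$ and $X=N_{\le0}$. A tuple is {\em short} if its length is at most $\lambda$.

A {\em standard} tuple is a tuple $b$ from $N_1$. The corresponding tuple from $N_t$ is denoted by $b_t$. By Definition \ref{de:tower}(1), the $b_t$ with $t>0$ form a coheir sequence over $N_0$ along any decreasing sequence of indices. Those with $t<1$ form a coheir sequence over $N_1$ along any increasing sequence of indices.

A tuple $c$ is {\em good} if $c\le_X N_1$. This depends only on $\tp(c/X)$. The whole of $N_{>0}$ is good, by Definition \ref{de:tower}(1) and indiscernibility. Every tuple is conjugate over $N_1$ to a good one.

For a type $r(x,y)$ without parameters, let $\Ind(r)$ be the set of pairs $(b,c)$ for which there are $b'\equiv_N b$ and $c'\equiv_N c$ with $r(b',c')$ and $b'\indK_N c'$. The next lemma is the main step. It says that for good tuples only the Lascar strong type matters.

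\begin{Lemma}\label{le:key}
Let $b$ be standard, and let $c\eqL c'$ be good. If $(b,c)\in\Ind(r)$, then $(b,c')\in\Ind(r)$. The same holds with the coordinates exchanged.
\end{Lemma}

\begin{Proof}
The last sentence follows from the first assertion by symmetry of $\indK_N$. Let $B=\seq{b_t}{0<t<1}$. For $i=0,1$, call a tuple $d$ {\em $i$-compatible} if
\[
\tp(d/N_i)\cup\bigcup_{0<t<1}r(b_t,y)
\]
is consistent. By Fact \ref{fa:KR}(1) and Ramsey, $(b,d)\in\Ind(r)$ if and only if $d$ is $0$-compatible.

We claim first that if $d$ is $i$-compatible and $d\indK_{N_i}N_{1-i}$, then $d$ is $(1-i)$-compatible. By Ramsey there is $d'\equiv_{N_i}d$ such that $r(b_t,d')$ holds for $0<t<1$ and $B$ is $N_id'$-indiscernible. Then $d'\indK_{N_i}B$. Also $B\le_{N_0N_1}N_i$, so $B\indK_{N_i}N_{1-i}$. Fact \ref{fa:KR}(3) gives $d''$ with $d''\equiv_{N_iB}d'$ and $d''\equiv_{N_0N_1}d$. This proves the claim.

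Next suppose that $c\equiv_P c'$ for a model $P$ such that $Pcc'$ is good. By minimality, $N_{>0}\le_X N_1\le_X P$. So there is $C\equiv_X N_{>0}$ with $C\le_{Xcc'}P$. By Ramsey we may assume that $C$ is $Xcc'$-indiscernible. Then $c\equiv_C c'$ by Lemma \ref{le:fs}(4), and
\[
Ccc'\le_X Pcc'\le_X N_1.
\]
Apply to $c$ and $c'$ an automorphism over $X$ which sends $C$ to $N_{>0}$. This does not affect $0$-compatibility. We now have:
\begin{itemize}
\item $c\equiv_{N_1}c'$;
\item $N_{>0}$ is $Xcc'$-indiscernible, so $cc'\indK_{N_0}N_1$;
\item $N_1cc'$ is good.
\end{itemize}
The sequence $N_{\le0}$ is $N_1$-indiscernible. By the last item and Lemma \ref{le:fs}(4), it is $N_1cc'$-indiscernible. Hence $cc'\indK_{N_1}N_0$ as well.

If $c$ is $0$-compatible, the claim shows that it is $1$-compatible. Then $c'$ is $1$-compatible, and the claim shows that $c'$ is $0$-compatible.

Finally let $c\eqL c'$ be any good tuples. Moving $c$ over $X$, we may assume that $c\le_{Xc'}N_1$, so that $cc'$ is good. They are still Lascar equivalent. Choose $c=c_0,\dots,c_n=c'$ and models $P_j$ with $c_j\equiv_{P_j}c_{j+1}$. By Lemma \ref{le:fs}(3), we can move them over $cc'$ so that together they form a good tuple. Now apply the preceding case $n$ times.
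\end{Proof}

\begin{Lemma}\label{le:start}
Let $b$ be standard, of any length, and let $\seq{b_t}{t>0}$ be $d$-indiscernible. Then $(d^*,b)\in\Ind(\tp(d,b))$ for every good $d^*\eqL d$.
\end{Lemma}

\begin{Proof}
By Lemma \ref{le:fs}(3) there is a good $d'\equiv_{N_{>0}}d$. We have $d'b_t\equiv db$ for all $t>0$, so $(d',b)\in\Ind(\tp(d,b))$. Since $d'\eqL d$, Lemma \ref{le:key} applies.
\end{Proof}

\begin{Definition}{\rm
For short $a$ and $b$, we write $a\indN b$ if there is $a'b'\eqL ab$ such that $b'$ is standard and $\seq{b'_t}{t>0}$ is $a'$-indiscernible.
}\end{Definition}

This relation is invariant under $\Autf(\C)$ and passes to subtuples. Invariance under all automorphisms will follow from Lemma \ref{le:two}.

\begin{Lemma}\label{le:char}
For short $a$ and $b$, the following are equivalent.
\begin{enumerate}
\item $a\indN b$.
\item For all standard $a^*\eqL a$ and $b^*\eqL b$, there is $a'b'\eqL ab$ with $a'\equiv_N a^*$, $b'\equiv_N b^*$ and $a'\indK_N b'$.
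\item There is $a'b'\eqL ab$ such that $a'\indK_N b'$ and $b'$ is conjugate over $N$ to a standard tuple.
\end{enumerate}
\end{Lemma}

\begin{Proof}
(2) $\Rightarrow$ (3) holds by fullness, and (3) $\Rightarrow$ (1) by Fact \ref{fa:KR}(1) and Ramsey.

(1) $\Rightarrow$ (2). We may assume that $b$ is standard and that $\seq{b_t}{t>0}$ is $a$-indiscernible. By Ramsey, it is indiscernible over a short model $d$ extending $a$. Put $r=\tp(d,b)$ and choose a standard $d_1\eqL d$. Choose also $d^*\eqL d$ having $a^*$ in the place of $a$. Moving $d^*$ over $N_1$, we can make it good.

Lemma \ref{le:start} gives $(d_1,b)\in\Ind(r)$. Two applications of Lemma \ref{le:key} give first $(d_1,b^*)\in\Ind(r)$ and then $(d^*,b^*)\in\Ind(r)$. Let $d'b'$ witness the last statement. Then $d'b'\equiv db$ and $d'\eqL d$. Since $d$ is a model, $d'b'\eqL db$. Let $a'$ be the part of $d'$ corresponding to $a$.
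\end{Proof}

\begin{Lemma}\label{le:props}
On short tuples, $\indN$ satisfies items (2), (3) and (4) of Theorem \ref{th:main}.
\end{Lemma}

\begin{Proof}
Condition (2) of Lemma \ref{le:char} is symmetric, so $\indN$ is symmetric. Clearly $a\indN\emptyset$.

For extension, we may assume that $bc$ is standard. Lemma \ref{le:char}(2) gives $a'\indK_N b$ with $a'b\eqL ab$. Moving $a'$ over $Nb$, we obtain $a'\indK_N bc$. Hence $a'\indN bc$.

For the independence theorem, choose standard tuples $a^*\eqL a_1\eqL a_2$ and $b_i^*\eqL b_i$. By Lemma \ref{le:char}(2), after applying an element of $\Autf(\C)$ to the given tuples, we have $b_i\equiv_N b_i^*$ and $b_1\indK_N b_2$. By the same lemma there are $a_i'\equiv_N a^*$ with $a_i'b_i\eqL a_ib_i$ and $a_i'\indK_N b_i$. Fact \ref{fa:KR}(3) gives $a\indK_N b_1b_2$ with $a\equiv_{Nb_i}a_i'$ for $i=1,2$. Since $a\equiv_N a^*$, Lemma \ref{le:char}(3) shows that $b_1b_2\indN a$.
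\end{Proof}

By induction, the independence theorem extends to finite sequences. If $c_i\indN c_{<i}$, $a_i\indN c_i$ and all the $a_i$ are Lascar equivalent, then there is $a$ with $ac_i\eqL a_ic_i$ for all $i$.

\begin{Lemma}\label{le:min}
Let $d$ be a short tuple containing a model, and let $P$ be a model minimal over $d$. Then $e\indN d$ for every short tuple $e$ from $P$.
\end{Lemma}

\begin{Proof}
Take a copy $\seq{C_t}{t\ge0}$ of $N_{\ge0}$ over $P$ with $C_{\ge0}\le_d P$. By Ramsey, we can move $C_{>0}$ over $C_0$ so that it is $d$-indiscernible and still satisfies $C_{>0}\le_d P$. Both moves belong to $\Autf(\C)$. Moving $P,d,e$ instead, we may assume that $N_{>0}$ is $d$-indiscernible and $N_1\le_d P$. By minimality, $P\le_d N_1$.

Apply Lemma \ref{le:start} to $b=N_1$ and a standard $d^*\eqL d$. After moving $P,d,e$ over $N_1$, we have $d\equiv_N d^*$ and $N_1\indK_N d$, and still $P\le_d N_1$. Choose $e'\equiv_d e$ with $e'\le_{Nd}N_1$. Then $e'\indK_N d$, so $e'\indN d$ by Lemma \ref{le:char}(3). Since $d$ contains a model, $e'd\eqL ed$.
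\end{Proof}

\begin{Lemma}\label{le:two}
The relation $\indN$ is the same for all $\lambda$-full towers.
\end{Lemma}

\begin{Proof}
Let $\N'$ be another $\lambda$-full tower and suppose that $a\indN b$. It is enough to prove $a\ind^{\N'}b$. By extension and monotonicity we may assume that $b$ is a model, and by invariance under $\Autf(\C)$ that it is standard for $\N'$. Write $b'_t$ for the corresponding tuple from $N'_t$, and put $p(x,b)=\tp(a/b)$.

For $t_0<\dots<t_n$, Lemma \ref{le:min} gives $b'_{t_n}\indN b'_{t_0}\dots b'_{t_{n-1}}$. All the $b'_t$ are Lascar equivalent to $b$. By the independence theorem for $\indN$ and compactness, $\bigcup_{t>0}p(x,b'_t)$ is consistent. By Ramsey, $\seq{b'_t}{t>0}$ is indiscernible over some $a'\equiv_b a$. As $b$ is a model, $a'b\eqL ab$.
\end{Proof}

We now define $a\ind b$ to mean $a\indN b$, where $\N$ is any $\lambda$-full tower and $\lambda\ge|T|$ bounds the lengths of $a$ and $b$. Lemma \ref{le:two} shows that this is well defined. An automorphism takes a $\lambda$-full tower over $A$ to a $\lambda$-full tower over the image of $A$, so the relation is invariant.

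\bigskip
\begin{Proof}[Proof of Theorem \ref{th:G}]
By extension there is $a''\eqL a$ with $a''\ind aa'$. Apply Lemma \ref{le:char}(2) to $a''$ and $a$, using the same standard tuple for both. It follows that $a''\equiv_P a$ for a conjugate $P$ of $N$. In the same way $a''\equiv_Q a'$ for a model $Q$.
\end{Proof}

\begin{Proof}[Proof of Theorem \ref{th:main}]
Items (2)--(4) are Lemma \ref{le:props}. If $a$ and $b$ are short, $b$ is standard and $p(x,b)=\tp(a/b)$, then
\begin{equation}\label{eq:test}
a\ind b\iff\bigcup_{t>0}p(x,b_t)\mbox{ is consistent.}
\end{equation}
The forward direction follows from Lemma \ref{le:char}(2) and Fact \ref{fa:KR}(1). The converse follows from Ramsey and invariance. Every tuple is standard for some sufficiently full tower, so (\ref{eq:test}) gives items (1) and (7).

We turn to (5). By Lemma \ref{le:min}, applied with a larger $\lambda$, every tower satisfies $N_t\ind N_{<t}$. This gives the required sequences. Let $\seq{b_n}{n<\omega}$ be any sequence as in (5). If $a\ind b_0$, then $\bigcup_n p(x,b_n)$ is consistent by the independence theorem.

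For the converse, fix a sufficiently full tower and a standard $e\eqL b_0$. We claim that for every $n$ there is $d=(d_0,\dots,d_{n-1})$ with
\[
d\eqL b_{<n},\qquad d\ind N,\qquad d_i\equiv_N e,\qquad d_{<i}\indK_N d_i\quad(i<n).
\]
The case $n=0$ is trivial. Suppose that $d$ is given. Each term of
\[
\seq{N_s}{s\le0}\mbox{ followed by }\seq{e_t}{t>0}
\]
is independent from the earlier terms. By the independence theorem, Theorem \ref{th:G} and compactness, there is $d'$ such that
\[
d'N_s\equiv dN\quad(s\le0),\qquad d'e_t\eqL b_{\le n}\quad(t>0).
\]
By Ramsey we can first make $\seq{e_t}{t>0}$ indiscernible over $N_{\le0}d'$, and then make $N_{\le0}$ indiscernible over $d'$ and all the $e_t$ with $t>0$. The displayed conditions are preserved, and the second step preserves the first. Now $d'\equiv_N d$ and $d'\indK_N e$. Applying (\ref{eq:test}) and invariance to finite subtuples of $N$, we also get $d'e\ind N$. So $d'e$ satisfies the claim for $n+1$.

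By compactness and Ramsey, there is an $N$-indiscernible sequence $\seq{d_n}{n<\omega}$ of the same type as $\seq{b_n}{n<\omega}$, with $d_n\equiv_N e$ and $d_n\indK_N d_{<n}$. If $\bigcup_n p(x,b_n)$ is consistent, Fact \ref{fa:KR}(4) shows that no formula in $p(x,e)$ Kim-divides over $N$. Hence $\bigcup_{t>0}p(x,e_t)$ is consistent, and $a\ind b_0$ by (\ref{eq:test}). This proves (5).

For (6) we display the bases again. We claim that for every $C\supseteq B$ there is $a'\equiv_B a$ with $a'\ind_A C$ and $a'\ind_B C$. By extension and invariance, there is a model $P\supseteq B$ with $P\ind_A a$. By Lemma \ref{le:fs}(2) and Ramsey, there is a sufficiently full tower $\N'$ over $B$ which is $Ba$-indiscernible and satisfies $\N'\le_{Ba}P$. Choose $C'\equiv_B C$ in $N'_1$. Then $a\ind_B C'$ by definition. Since $C'\le_{Ba}P$, item (1) gives $C'\ind_A a$. Moving $C'$ to $C$ over $B$ proves the claim.

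Using the claim, choose $a_n\equiv_B a$ with $Ba_{<n}\ind_A a_n$ and $a_{<n}\ind_B a_n$. These conditions are type-definable by item (1), because $\tp(a_n/B)$ is fixed. By Ramsey we may assume that the sequence is $B$-indiscernible and that $a_0=a$. Since $c\ind_B a$, item (5) over $B$ shows that $\tp(c/Ba)$ is consistent along it. Then so is $\tp(Bc/Aa)$, and item (5) over $A$ gives $Bc\ind_A a$.

Finally, by (7), coheir sequences and nonforking Morley sequences are among the sequences in (5). Kim-independence over models, and that of \cite{DKR}, are characterized by consistency along these sequences. So they agree with $\ind$.
\end{Proof}

\section{Some remarks}

Towers are also useful when $T$ is not NSOP$_1$. We recall two results of Hanson \cite{Ha} on bounded ultraimaginary independence $\ind^{bu}$. First, $b\ind^{bu}_A c$ if and only if $\Autf(\C/Ab)$ and $\Autf(\C/Ac)$ generate $\Autf(\C/A)$. Second, an $A$-indiscernible sequence is a total $\ind^{bu}$-Morley sequence over $A$ if and only if $I\ind^{bu}_A J$ for some infinite $I$ and $J$ whose concatenation has its EM-type over $A$. He proved in ZFC that $\ind^{bu}$ has full existence, and he obtained total Morley sequences from an Erd\H{o}s cardinal.

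\begin{Theorem}
Let $T$ be any complete first-order theory. Every tuple $b$ begins a total $\ind^{bu}$-Morley sequence over any given set $A$.
\end{Theorem}

\begin{Proof}
Add constants for $A$, and carry out the construction of Theorem \ref{th:tower} for a model $M$ containing $b$. The sequence $\seq{e_i(b)}{i\in\{0,1\}\times\Q}$ is indiscernible, and its terms have the type of $b$. Its two halves lie in $N_0$ and $N_1$. So it suffices to show that the group $H$ generated by $\Aut(\C/N_0)$ and $\Aut(\C/N_1)$ contains $\Aut(\C/P)$ for every model $P$.

Conjugating by an element of $\Aut(\C/N_1)$, we may assume that $P\le_{N_0}N_1$. By minimality, $N_1\le_{N_0}P$. Let $\tau\in\Aut(\C/P)$, and let $c$ enumerate $N_0$. By Lemma \ref{le:fs}(1), there is $\eta\in\Aut(\C/N_0)$ with $\eta N_1\le_{c\,\tau(c)}P$. Then $c\equiv_{\eta N_1}\tau(c)$. Thus $\tau$ agrees on $N_0$ with an element of $\Aut(\C/\eta N_1)$, which is a subgroup of $H$. Hence $\tau\in H$.
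\end{Proof}

Hanson also allows hyperimaginary parameters and continuous theories, which we have not treated. Nor have we proved local character for the relation of Theorem \ref{th:main} along chains of arbitrary sets.

\end{document}
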